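\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}[section]
\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\perm}{perm}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rad}{rad}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\fq}{\mathfrak q}

\title{Permanental Ideals of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $r$, we describe the minimal primes and the isolated primary
components of the ideal of $(r\times r)$-subpermanents of a large generic
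matrix in terms of those for matrices of size at most $(2r-2)\times(2r-2)$.
This size is optimal. The characteristic is assumed to be $0$ or at least
$2r-1$, and in these characteristics we prove Kirkup's conjecture. The same
method proves Kahn's permanental rank conjecture in characteristic $0$, and
shows that a smallest essential cover of the $n$-cube has exactly
$\lceil n/2\rceil+1$ hyperplanes.
\end{abstract}

\maketitle

\section{Introduction.}

The minors of a fixed size of a generic matrix generate a prime ideal. The
subpermanents usually do not. Laubenbacher and Swanson \cite{LS} found a
primary decomposition of the ideal of $(2\times2)$-subpermanents. In
particular, outside characteristic $2$, a matrix on which these permanents
vanish is supported in one row, in one column, or in one $(2\times2)$-block.

Much less is known about larger permanents. Kirkup \cite{K} listed the minimal
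primes for $(3\times3)$-permanents, and made a conjecture which would reduce
the case of $(r\times r)$-permanents to matrices with fewer than $2r$ rows and
columns. As far as we know, it has been open for every $r\ge4$. Boralevi,
Carlini, Micha{\l}ek and Ventura \cite{BCMV} studied the heights of permanental
ideals. Xie \cite{X} recently determined all these heights, and proved that the
maximal permanents of a generic $r\times(r+1)$ matrix generate a radical ideal.
These results do not classify the components for general $r$.

The \emph{permanent} of an $(n\times n)$-matrix $A=(a_{ij})$ is
\[
\perm(A)=\sum_{\sigma\in S_n}a_{1\sigma(1)}\cdots a_{n\sigma(n)}.
\]
For any matrix $A$, let $P_r(A)$ be the ideal generated by its
$(r\times r)$-subpermanents. Over a field, the \emph{permanental rank} $\prk A$
is the largest size of a nonzero subpermanent. We write $A[I,J]$ for the
submatrix with rows $I$ and columns $J$, and $I^c$ for the complement of $I$.
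The empty matrix has permanent and determinant $1$. A \emph{line} is a row or a
column.

Throughout, $r\ge2$, $F$ is a field, $M=(x_{ij})$ is an $(m\times n)$-matrix of
variables, and $R=F[x_{ij}]$. We assume that \emph{the characteristic of $F$ is
$0$ or at least $2r-1$.} For $r=2$ this is the hypothesis of \cite{LS}.

We prove that the picture found in \cite{LS} persists for all $r$. On every
component of the zero set of $P_r(M)$ there is an integer $s$ such that $r-1-s$
lines are unconstrained, while the rest of the matrix is supported in a block
of size at most $2s\times2s$ and has permanental rank $s$. The bound $2s$ is
attained for every $s$. For $m,n\ge2r-1$ we determine exactly which primes of
this shape are minimal, and we express their primary components through the
block. The number of minimal primes is then a polynomial of degree $2r-2$ in
each of $m$ and $n$. Along the way we prove Kirkup's conjecture in the stated
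characteristics.

Everything rests on one fact which mixes permanents with determinants: a square
matrix with no zero on its diagonal has a nonzero minor whose complementary
subpermanent is also nonzero (Theorem~\ref{detperm}). We prove it with
logarithmic forms on a hyperplane arrangement, using the method of Esnault,
Schechtman and Viehweg \cite{ESV}. It has two further consequences. One is
Kahn's conjecture (see \cite{Y}) in characteristic $0$. The other concerns
essential covers of the $n$-cube by hyperplanes. Linial and Radhakrishnan
\cite{LR} constructed such covers of size $\lceil n/2\rceil+1$, and we show that
no smaller one exists. The best earlier lower bound that we know, due to
Sauermann and Xu \cite{SX}, is of order $(n/\log n)^{2/3}$.

Three things are left open. Kirkup made his conjecture for all characteristics
$p>r$, and we do not reach the primes with $r<p<2r-1$. We do not list the
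finitely many primes which occur in the block for each $s$. Finally, we find
many embedded primes, but we do not claim to find them all.

\section{Logarithmic Forms.}

This section contains the geometric tools. They are known, and we include
proofs because we need them in positive characteristic as well.

Let $k$ be an algebraically closed field and $V$ a $k$-vector space of dimension
$w\ge1$. For a vector space $Z$ put
$\PP(Z)=\operatorname{Proj}\operatorname{Sym}Z$, so that the elements of $Z$ are
linear forms on $\PP(Z)$. An \emph{arrangement} is a finite set $\cA$ of
nonzero, pairwise non-proportional elements which span $V$. A \emph{flat} is a
nonzero subspace spanned by elements of $\cA$. Let $U\subset\PP(V)$ be the open
set where no element of $\cA$ vanishes. Let $X$ be the closure of $U$ in
$\prod_Z\PP(Z)$, the product being over all flats, and let $D=X\setminus U$.
This is the wonderful model of De Concini and Procesi \cite{DP}, and the
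following charts are theirs.

Let $g=(g_1,\dots,g_w)$ be an ordered basis of $V$ contained in $\cA$. Put
$Z_e=\langle g_1,\dots,g_e\rangle$, and $t_e=g_e/g_{e+1}$ for $e<w$. The
\emph{level} of a nonzero form $h=\sum c_ig_i$ is the least $e$ with $h\in Z_e$.
If $h$ has level $e$, then $c_e\ne0$ and
\begin{equation}\label{chart}
\frac h{g_w}=t_e\cdots t_{w-1}\,u_h,\qquad
u_h=\frac h{g_e}=c_e+c_{e-1}t_{e-1}+\dots+c_1t_1\cdots t_{e-1}.
\end{equation}
Let $X_g=\operatorname{Spec}k[t_1,\dots,t_{w-1}][u_h^{-1}\mid h\in\cA]$. By
\eqref{chart}, $U$ is the open subset $t_1\cdots t_{w-1}\ne0$ of $X_g$.

\begin{lemma}\label{charts}
The $X_g$ form an open cover of $X$. Hence $X$ is smooth and projective of
dimension $w-1$, and $D$ is a divisor with simple normal crossings.
\end{lemma}

\begin{proof}
Let $O_g$ be the open set of points $x=(x_Z)$ of $X$ such that, for each $e$, no
$h\in\cA$ of level $e$ vanishes at $x_{Z_e}$. On $O_g$ the $t_e$ are regular and
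the $u_h$, $h\in\cA$, are units. This gives a morphism $O_g\to X_g$.
Conversely, let $Z$ be a flat and let $h\in\cA\cap Z$ have the largest possible
level. By \eqref{chart}, $h'/h$ is regular on $X_g$ for all $h'\in Z$. So
$U\to\PP(Z)$ extends to $X_g$, and $h$ does not vanish on the image. This gives
a morphism $X_g\to O_g$. Both morphisms are the identity on the dense set $U$,
so they are mutually inverse.

Given $x\in X$, choose a flag downwards from $Z_w=V$. The elements of
$\cA\cap Z_e$ which vanish at $x_{Z_e}$ span a proper subspace of $Z_e$. Enlarge
it to a hyperplane $Z_{e-1}$ of $Z_e$ spanned by elements of $\cA$, and choose
$g_e\in\cA\cap(Z_e\setminus Z_{e-1})$. Then $x\in O_g$.
\end{proof}

Let $W$ be the $k$-span of the forms $d\log(h/h')$ with $h,h'\in\cA$. On $X_g$
the sheaf $\Omega^1_X(\log D)$ is free on the $d\log t_e$, so it is generated by
$W$. Over $\mathbb C$ the next lemma follows from theorems of Brieskorn and
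Deligne, as in \cite{ESV}; for results in arbitrary characteristic see also
\cite{L}.

\begin{lemma}\label{vanishing}
For all $i$ and all $q>0$ we have $H^q(X,\Omega^i_X(\log D))=0$. The space
$H^0(X,\Omega^i_X(\log D))$ is spanned by the wedge products of $i$ elements
of $W$.
\end{lemma}

\begin{proof}
Let $Y$ be a smooth projective variety containing $U$ as the complement of a
simple normal crossing divisor $\Delta$, and let $f\colon X\to Y$ be a morphism
which is the identity on $U$. The map
$f^*\Omega^1_Y(\log\Delta)\to\Omega^1_X(\log D)$ is onto, because its image
contains $W$. The two bundles have the same rank, so it is an isomorphism. For a
birational morphism of smooth projective varieties one has $f_*\cO_X=\cO_Y$ and
$R^qf_*\cO_X=0$ for $q>0$ (\cite{H} in characteristic $0$, \cite{CR} in
characteristic $p$). By the projection formula,
$H^q(X,\Omega^i_X(\log D))=H^q(Y,\Omega^i_Y(\log\Delta))$. So it suffices to
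prove the lemma for one such pair $(Y,\Delta)$.

We use induction on $|\cA|$. If $\cA$ is a basis, take $Y=\PP(V)$. Then
$\Omega^1_Y(\log\Delta)=W\otimes\cO_Y$, and the lemma is clear.

Otherwise choose $h\in\cA$ such that $\cA'=\cA\setminus\{h\}$ spans $V$. Let
$\cA''$ be the arrangement in $V/kh$ given by the images of the elements of
$\cA'$, taken up to scalars. We mark the objects attached to $\cA'$ and $\cA''$
with primes. Take $Y=X'$, with $f$ the projection. Then $\Delta=D'+H$, where $H$
is the closure of $U'\cap\{h=0\}=U''$.

In a chart $X'_g$ the divisor $H$ is given by $u_h=0$, since no $t_i$ divides
$u_h$. The level $e$ of $h$ is at least $2$, and at a point of $H$ we have
\[
t_{e-1}\,\partial u_h/\partial t_{e-1}=u_h-c_e=-c_e\ne0.
\]
So $t_{e-1}\neq0$ at this point, and $u_h$ can replace $t_{e-1}$ as a local
coordinate. Thus $\Delta$ has simple normal crossings. For each flat $Z$ of
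$\cA'$, the map $U''\to\PP(Z)$ factors through the linear subspace
$\PP(\bar Z)$, where $\bar Z$ is the image of $Z$ in $V/kh$. The $\bar Z$ are
exactly the flats of $\cA''$. Hence $H=X''$ and $H\cap D'=D''$, and we have the
residue sequence
\[
0\longrightarrow\Omega^i_{X'}(\log D')\longrightarrow\Omega^i_{X'}(\log\Delta)
\longrightarrow\Omega^{i-1}_{X''}(\log D'')\longrightarrow0.
\]
The vanishing follows by induction. Let $\eta$ be a global section of the middle
term. By induction its residue is the restriction of a sum $\xi$ of products of
elements of $W'$. For any $h'\in\cA'$, the form $\eta-d\log(h/h')\wedge\xi$ is
then a section of the first term, and induction finishes the proof.
\end{proof}

Let $K$ be the function field of $X$. For a divisor $E$ supported on $D$ put
\[
\cC(E)=\Omega^\bullet_X(\log D)\otimes\cO_X(-E).
\]
This is a subcomplex of the constant complex $\Omega^\bullet_K$ of rational
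forms, with the usual differential. Constant sheaves on $X$ are flasque in the
Zariski topology, so the inclusion induces a map
\[
\mathbb H^{w-1}(X,\cC(E))\longrightarrow\Omega^{w-1}_K/d\Omega^{w-2}_K .
\]
Let $G(E)$ be its image. It contains the class of every global section of
$\cC(E)^{w-1}$, and $G(E)\subset G(E')$ whenever $E\ge E'$. The next lemma is a
standard argument; compare \cite[\S2]{EV} and \cite{ESV}.

\begin{lemma}\label{shift}
\begin{enumerate}
\item Let $D_0$ be a component of $D$ whose coefficient in $E$ is nonzero in
$k$. Then $G(E+D_0)=G(E)$.
\item Let $E$ be the divisor of a unit $\Phi$ on $U$. Then $G(E)$ is spanned by
the classes of the forms $\Phi\,\eta_1\wedge\dots\wedge\eta_{w-1}$ with
$\eta_i\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c$ be the coefficient. In a chart which meets $D_0$, this divisor is
$t_e=0$ for some $e$. Contraction $\iota$ with $t_e\,\partial/\partial t_e$
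preserves both $\cC(E)$ and $\cC(E+D_0)$. The Lie derivative $d\iota+\iota d$
kills each $d\log t_i$ and maps $\cO_X$ into $t_e\cO_X$, so it acts on
$\cC(E)/\cC(E+D_0)$ as multiplication by $c$. Hence this quotient is exact, and
the two complexes have the same hypercohomology.

(2) Here $\cC(E)^i=\Phi\,\Omega^i_X(\log D)$. By Lemma~\ref{vanishing} these
sheaves have no higher cohomology. So the hypercohomology is computed by their
global sections, which the same lemma describes.
\end{proof}

\section{Nonzero Permanents.}

In this section we show that certain patterns of nonzero entries force a nonzero
permanent, whatever the values of the entries are.

\begin{theorem}\label{detperm}
Let $A$ be a $(w\times w)$-matrix over a field $k$ of characteristic $0$ or at
least $w$, with $a_{11}a_{22}\cdots a_{ww}\ne0$. Then there are sets $I,J$ of
the same size, possibly empty, such that $1\notin I$ and
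\[
\det A[I,J]\cdot\perm A[I^c,J^c]\ne0.
\]
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed and that $w\ge2$. Let $V$ have
basis $y_1,\dots,y_w$, and put $\ell_i=\sum_ja_{ij}y_j$. Let $\cA$ consist of
the forms $y_1,\dots,y_w,\ell_1,\dots,\ell_w$, taken up to scalars. Put
\[
\Phi=\frac{\ell_1\cdots\ell_w}{y_1\cdots y_w}.
\]
Let $E$ be the divisor of $\Phi$ on $X$, let $E_+$ be its divisor of zeros, and
let $D_+$ be the reduced divisor with the same support as $E_+$.

For nonzero $h_1,\dots,h_w\in V$ put
\[
\omega(h_1,\dots,h_w)=d\log(h_1/h_w)\wedge\dots\wedge d\log(h_{w-1}/h_w),
\]
and let $\omega_0=\omega(y_1,\dots,y_w)$. Contracting
$d\log h_1\wedge\dots\wedge d\log h_w$ with the Euler vector field gives
\begin{equation}\label{omega}
\omega(h_1,\dots,h_w)=\det(h_1,\dots,h_w)\,
\frac{y_1\cdots y_w}{h_1\cdots h_w}\,\omega_0,
\end{equation}
where the determinant is taken in the basis $y_1,\dots,y_w$.

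We first show that $\omega_0$ is a global section of $\cC(D_+)^{w-1}$. Consider
a component of $D$, given by $t_e=0$ in a chart $X_g$. By \eqref{chart}, its
coefficient in $E$ is
\[
\lambda=\#\{i\mid\ell_i\in Z_e\}-\#\{j\mid y_j\in Z_e\}.
\]
The form $\omega(g)=d\log t_1\wedge\dots\wedge d\log t_{w-1}$ generates
$\Omega_X^{w-1}(\log D)$ on $X_g$. By \eqref{chart} and \eqref{omega}, the order
of $\omega_0/\omega(g)$ along the component is
\[
\kappa=\dim Z_e-\#\{j\mid y_j\in Z_e\}\ \ge\ 0.
\]
If $\kappa=0$, then $Z_e$ is spanned by some of the $y_j$. Since $a_{ii}\ne0$,
it then contains $y_i$ whenever it contains $\ell_i$, and so $\lambda\le0$. Thus
$\lambda>0$ implies $\kappa\ge1$, which is what we claimed.

The coefficients of $E_+$ are at most $w$. So we can pass from $D_+$ to $E_+$ by
steps, each of which raises one coefficient from $c$ to $c+1$ with
$1\le c\le w-1$. These integers $c$ are nonzero in $k$. By
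Lemma~\ref{shift}(1), and because $E_+\ge E$,
\begin{equation}\label{class}
[\omega_0]\in G(D_+)=G(E_+)\subset G(E).
\end{equation}

Put $z_j=y_j/y_w$ and embed $K$ in the field $k((z_1))\cdots((z_{w-1}))$ of
iterated Laurent series. For $f\in K$ let $\res(f\omega_0)$ be the constant term
of $f$. An exact form of top degree is a sum of forms
$(z_j\,\partial f/\partial z_j)\,\omega_0$, so $\res$ vanishes on it. Also
$\res\omega_0=1$. Hence \eqref{class} and Lemma~\ref{shift}(2) show that the
alternating form
\[
(\eta_1,\dots,\eta_{w-1})\longmapsto
\res(\Phi\,\eta_1\wedge\dots\wedge\eta_{w-1})
\]
on $W$ is not zero. It vanishes when $\eta_1=d\log\Phi$, because the argument of
$\res$ is then $d(\Phi\,\eta_2\wedge\dots\wedge\eta_{w-1})$. Now
\[
d\log\Phi=\sum_id\log(\ell_i/y_w)-\sum_jd\log(y_j/y_w),
\]
so $W$ is spanned by $d\log\Phi$ and the forms $d\log(h/y_w)$ with $h$ in the
list $\ell_2,\dots,\ell_w,y_1,\dots,y_{w-1}$. Therefore
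$\res(\Phi\,\omega(h_1,\dots,h_{w-1},y_w))\ne0$ for some distinct members
$h_1,\dots,h_{w-1}$ of this list.

The forms $h_1,\dots,h_{w-1},y_w$ are the $\ell_i$ with $i\in I$ and the $y_j$
with $j\notin J$, for some sets with $|I|=|J|$ and $1\notin I$. By
\eqref{omega},
\[
\Phi\,\omega(h_1,\dots,h_{w-1},y_w)
=\pm\det A[I,J]\ \frac{\prod_{i\notin I}\ell_i}{\prod_{j\notin J}y_j}\ \omega_0 .
\]
The constant term of the fraction is $\perm A[I^c,J^c]$. This proves the
theorem.
\end{proof}

\begin{remark}
The hypothesis on the characteristic is sharp, as the all-ones matrix of size
$p+1$ in characteristic $p$ shows. The comparison of the poles of $\omega_0$
with the zeros of $\Phi$ was suggested by the work of Duistermaat and van der
Kallen \cite{DK} on constant terms of powers of a Laurent polynomial.
\end{remark}

For a set $S$ of rows of a matrix $A$, let $\Gamma(S)$ be the set of columns
which have a nonzero entry in some row of $S$. The permanent of a block
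triangular matrix is the product of the permanents of its diagonal blocks. Hence
\begin{equation}\label{triangular}
\prk A\ge\prk A[S,C]+\prk A[S^c,C^c]\qquad\text{if }\Gamma(S)\subset C.
\end{equation}

\begin{theorem}\label{hall}
Let $A$ be a matrix with $d$ rows over a field of characteristic $0$ or at least
$2d-1$. If $|\Gamma(S)|\ge2|S|-1$ for every nonempty set $S$ of rows, then
$\prk A=d$.
\end{theorem}

\begin{proof}
We use induction on $d$. Suppose first that $|\Gamma(S)|=2|S|-1$ for some
nonempty proper subset $S$ of the rows. For $T\subset S^c$ we have
\[
|\Gamma(T)\setminus\Gamma(S)|=|\Gamma(S\cup T)|-|\Gamma(S)|\ge2|T|.
\]
So $A[S,\Gamma(S)]$ and $A[S^c,\Gamma(S)^c]$ both satisfy the hypothesis, and we
are done by induction and \eqref{triangular}.

So assume that $|\Gamma(S)|\ge2|S|$ for all proper subsets $S$. Form a matrix
with $2d-1$ rows by taking the first row of $A$ once and every other row twice.
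Any $t$ of its rows have nonzero entries in at least $t$ columns. By Hall's
marriage theorem, we can choose and order $2d-1$ of its columns so as to get a
square matrix $A'$ with no zero on the diagonal. Let $I,J$ be given by
Theorem~\ref{detperm}. The set $I$ does not contain the first row. It does not
contain both copies of another row, since $\det A'[I,J]\ne0$. So $I^c$ contains
a copy of every row of $A$. The Laplace expansion of $\perm A'[I^c,J^c]\neq0$
along one copy of each row shows that some $(d\times d)$-subpermanent of $A$ is
nonzero.
\end{proof}

\begin{remark}
It follows that $\rad(P_r(M))$ contains every product of $2r-1$ entries from
distinct columns, one taken from one row and two from each of $r-1$ other rows.
For $r=2$ these are the monomials of \cite[Lemma 2.1]{LS}. Kirkup \cite{K}
proved Theorem~\ref{hall} for matrices with no zero entry, in characteristic $0$
or greater than $d$.

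The number $2d-1$ of columns cannot be lowered. Let $\zeta$ be a primitive $d$th
root of unity, and let $u$ and $v$ be the sums of two disjoint sets of $d-1$
variables. The product $\prod_{i=1}^d(u-\zeta^iv)=u^d-v^d$ contains no
squarefree monomial. So the coefficient matrix of its factors is a
$d\times(2d-2)$ matrix with no zero entry and no nonzero maximal permanent. For
$d=4$ this example is in \cite{K}.
\end{remark}

Before returning to ideals we draw two consequences. Kahn conjectured that
$\prk(A\ A)=d$ for every invertible $(d\times d)$-matrix $A$ over any field; see
\cite{Y}.

\begin{corollary}\label{kahn}
Let $A$ and $A'$ be invertible $(d\times d)$-matrices over a field of
characteristic $0$ or at least $2d-1$. Then the $(d\times2d)$-matrix $(A\ A')$
has permanental rank $d$.
\end{corollary}

\begin{proof}
Every set $S$ of rows of $(A\ A')$ satisfies $|\Gamma(S)|\ge2|S|$.
\end{proof}

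A family of affine hyperplanes in $\mathbb R^n$ is an \emph{essential cover} of
$\{0,1\}^n$ if it covers $\{0,1\}^n$, no proper subfamily does, and every
variable occurs in the equation of some member. As in \cite{LR}, we use the
Combinatorial Nullstellensatz \cite{A}: a polynomial of degree $t$ which
contains a squarefree monomial of degree $t$ is nonzero at some point of the
cube. See also Saxton \cite{S} for earlier work toward a linear bound.

\begin{corollary}\label{covers}
The smallest size of an essential cover of $\{0,1\}^n$ is $\lceil n/2\rceil+1$.
\end{corollary}

\begin{proof}
Covers of this size are constructed in \cite{LR}. Suppose that the hyperplanes
$\ell_i=\mu_i$, $1\le i\le d$, form an essential cover with $n\ge2d-1$. Let $A$
be the coefficient matrix of the linear forms $\ell_i$, and put
$\delta(S)=|\Gamma(S)|-2|S|$. Let $S$ minimize $\delta$ among the proper subsets
of the rows. Then $\delta(S)\le\delta(\emptyset)=0$, while the set of all rows
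has $\delta=n-2d\ge-1$. So $\delta(S\cup T)\ge\delta(S)-1$ for every
$T\subset S^c$. This says that $A[S^c,\Gamma(S)^c]$ satisfies the hypothesis of
Theorem~\ref{hall}.

Some vertex of the cube lies on none of the hyperplanes indexed by $S$. Fix thevariables in $\Gamma(S)$ at the values they have at this vertex. By
Theorem~\ref{hall}, the polynomial $\prod_{i\notin S}(\ell_i-\mu_i)$ in the
remaining variables contains a squarefree monomial of degree $|S^c|$. So it is
nonzero at some $0/1$ point, and this gives an uncovered vertex, a
contradiction. Thus $n\le2d-2$.
\end{proof}

\section{Minimal Primes.}

We now find the primes minimal over $P_r(M)$. By Laplace expansion, deleting a
line of a matrix lowers its permanental rank by at most $1$. Call the line
\emph{critical} if the permanental rank does drop.

\begin{lemma}\label{core}
Let $A$ be a matrix of permanental rank $s$ over a field of characteristic $0$
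or greater than $2s$. If $A$ has no critical row, then it has at most $2s$
nonzero columns.
\end{lemma}

\begin{proof}
Let $I$ be the set of rows of a nonzero $(s\times s)$-subpermanent. Among the
subsets $S$ of $I$ which minimize $|\Gamma(S)|-2|S|$, choose a largest one. Put
$C=\Gamma(S)$ and $T=I\setminus S$. Comparison with the empty set gives
$|C|\le2|S|$, and Laplace expansion gives $\prk A[S,C]=|S|$. By the choice of
$S$,
\[
|\Gamma(T')\setminus C|\ge2|T'|+1\qquad\text{for all nonempty }T'\subset T.
\]

Suppose that a row $i\notin I$ has a nonzero entry outside $C$. Then
$A[T\cup\{i\},C^c]$ satisfies the hypothesis of Theorem~\ref{hall}, with
$d\le s+1$. By \eqref{triangular}, $\prk A\ge|S|+|T|+1=s+1$, which is false.
Hence $\Gamma(T^c)=C$.

Theorem~\ref{hall} also gives $\prk A[T,C^c]=|T|$. So by \eqref{triangular}, the
rows outside $T$ form a matrix of permanental rank at most $s-|T|$. Adding back
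all but one of the rows in $T$ leaves the permanental rank below $s$. Thus every
row in $T$ is critical. It follows that $T$ is empty, so that all nonzero
columns are in $C$.
\end{proof}

For a prime $P$ of $R$, let $M(P)$ be the image of $M$ over the fraction field
of $R/P$. Then $P$ contains $P_r(M)$ if and only if $\prk M(P)<r$. The next
statement is Kirkup's conjecture \cite[Conjecture 1]{K}, under our assumption on
the characteristic.

\begin{corollary}\label{kirkup}
If $n\ge2r-1$, then every prime containing $P_r(M)$ contains either all entries
of some column of $M$, or all subpermanents of size $r-1$ of some $m-1$ rows of
$M$.
\end{corollary}

\begin{proof}
If the second alternative fails for $P$, then $M(P)$ has permanental rank $r-1$
and no critical row. By Lemma~\ref{core} it has a zero column.
\end{proof}

From now on let $m,n\ge r$, since otherwise $P_r(M)=0$. A \emph{frame}
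$\tau=(I,J,B)$ of \emph{order} $s$, where $0\le s\le r-1$, consists of the
following data:
\begin{enumerate}
\item a set $I$ of rows and a set $J$ of columns with $|I|+|J|=r-1-s$;
\item a submatrix $B$ of $M_\tau=M[I^c,J^c]$ with $\min\{2s,m-|I|\}$ rows and
$\min\{2s,n-|J|\}$ columns.
\end{enumerate}
If $m,n\ge2r-1$, then $B$ is always a $(2s\times2s)$-matrix. Let $L_\tau$ be the
ideal generated by the entries of $M_\tau$ which are not in $B$. Laplace
expansion gives
\begin{equation}\label{contain}
P_r(M)\subset P_{s+1}(M_\tau)\subset L_\tau+P_{s+1}(B).
\end{equation}

A \emph{core prime} of $B$ is a prime $\fq$ of the polynomial ring $F[B]$ which
is minimal over $P_{s+1}(B)$ and contains none of the ideals $P_s(B^-)$, where
$B^-$ is $B$ with one line deleted. For $s=0$ the block is empty, and the only
core prime is $0$. We use the same letter for an ideal of $F[B]$ and its
extension to $R$. The ring $R/(L_\tau+\fq)$ is a polynomial ring over
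$F[B]/\fq$ in the entries of the rows $I$ and the columns $J$. So $L_\tau+\fq$
is prime.

\begin{theorem}\label{minimal}
Every prime minimal over $P_r(M)$ has the form $L_\tau+\fq$, where
$\tau=(I,J,B)$ is a frame and $\fq$ is a core prime of $B$. If $m,n\ge2r-1$,
then conversely every ideal of this form is minimal over $P_r(M)$.
\end{theorem}

\begin{proof}
Let $P$ be minimal over $P_r(M)$. Consider the pairs $(I,J)$ for which
$M(P)[I^c,J^c]$ has permanental rank at most $s=r-1-|I|-|J|$. The pair
$(\emptyset,\emptyset)$ is one of them. Choose one with $s$ as small as
possible. If $s=0$, then $M(P)[I^c,J^c]$ is zero. If $s>0$, then deleting any
further line leaves permanental rank at least $s$, so this matrix has
permanental rank $s$ and no critical line. By Lemma~\ref{core} and its
transpose, its nonzero entries lie in at most $2s$ rows and at most $2s$
columns.

In both cases we get a frame $\tau=(I,J,B)$ such that $P$ contains
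$L_\tau+P_{s+1}(B)$ and none of the $P_s(B^-)$. Any prime
$\fq\subset P\cap F[B]$ minimal over $P_{s+1}(B)$ is then a core prime. By
\eqref{contain} and the minimality of $P$, we have $P=L_\tau+\fq$.

Now let $m,n\ge2r-1$, and let $P=L_\tau+\fq$ be any ideal of the stated form. By
\eqref{contain} and the first part, $P$ contains a minimal prime
$P'=L_{\tau'}+\fq'$, with $\tau'=(I',J',B')$ of order $s'$. We show that $P=P'$.

No entry of a row in $I$ lies in $P$. A row outside $I'$ has at most
$|J'|+2s'\le2r-2<n$ entries which are not in $L_{\tau'}$, so it has an entry in
$P'\subset P$. Hence $I\subset I'$, and in the same way $J\subset J'$. Suppose
that one of these inclusions is strict, and delete one of the extra lines from
$M_\tau$. Modulo $P'$, and hence modulo $P$, the remaining matrix has
permanental rank at most
\[
(|I'|+|J'|-|I|-|J|-1)+s'=s-1.
\]
So $s\ge1$ and $\fq$ contains some $P_s(B^-)$, a contradiction. Thus $I=I'$,
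$J=J'$ and $s=s'$.

Let $B_0$ be the submatrix formed by the rows and columns common to $B$ and
$B'$. As $P$ contains $L_\tau+L_{\tau'}$, it is generated by the entries of
$M_\tau$ outside $B_0$ together with polynomials in the entries of $B_0$. So $P$
is preserved by any permutation of the rows and columns of $M_\tau$ which fixes
those of $B_0$. Choosing one which carries $B$ to $B'$, we get
$P=L_{\tau'}+\fq''$ for a core prime $\fq''$ of $B'$. Now $\fq'\subset\fq''$,
and both are minimal over $P_{s+1}(B')$. Hence $P=P'$.
\end{proof}

\begin{remark}
For $s=1$ the only core prime is generated by the permanent of $B$, so for $r=2$
we recover the three types of minimal primes in \cite[Theorem 4.1]{LS}.

The size of the block cannot be reduced for any $s$. Consider the block diagonal
matrix with $s$ blocks
$\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. It has permanental
rank $s$, no critical line and no zero line. So any minimal prime of
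$P_{s+1}(B)$ which vanishes at this matrix is a core prime, and it contains no
whole line of $B$.
\end{remark}

\begin{corollary}\label{radical}
For all $m,n\ge r$,
\[
\rad(P_r(M))=\bigcap_\tau\bigl(L_\tau+\rad(P_{s+1}(B))\bigr),
\]
where $\tau=(I,J,B)$ runs over all frames and $s$ is its order. In particular,
the radical contains every product of $2r-1$ entries from distinct rows and
distinct columns.
\end{corollary}

\begin{proof}
Each ideal on the right is radical and contains $P_r(M)$, and each minimal prime
contains one of them. Among entries from distinct rows and columns, at most
$|I|+|J|+2s\le2r-2$ lie outside $L_\tau$.
\end{proof}

By K\"onig's theorem, the last assertion means that the nonzero entries of a
matrix $A$ of permanental rank $r-1$ over $F$ can be covered by $2(r-1)$ lines.
In our characteristics this strengthens Yu's inequality
$\operatorname{rank}A\le2\prk A$ \cite{Y}.

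Let $c_s(u,v)$ be the number of core primes of a generic $(2s\times2s)$-matrix
modulo which exactly the first $u$ rows and the first $v$ columns are nonzero.
This number does not depend on $m$, $n$ or $r$.

\begin{corollary}\label{count}
For $m,n\ge2r-1$, the number of minimal primes of $P_r(M)$ is
\[
\sum_{a+b+s=r-1}\ \sum_{0\le u,v\le2s}c_s(u,v)
\binom ma\binom{m-a}u\binom nb\binom{n-b}v .
\]
This is a polynomial of degree exactly $2r-2$ in each of $m$ and $n$.
\end{corollary}

\begin{proof}
By the proof of Theorem~\ref{minimal}, a minimal prime $P$ determines $I$ and
$J$, and for $B$ we may take any block containing the nonzero rows and columns
of $M(P)[I^c,J^c]$. Counting by $I$, $J$ and these rows and columns gives the
formula. Both $a+u$ and $b+v$ are at most $2r-2$, and $c_{r-1}(2r-2,2r-2)>0$ by
the remark above.
\end{proof}

\section{Primary Components.}

In this section $m,n\ge2r-1$. We show that the isolated primary components, like
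the minimal primes, come from the block. The unconstrained lines are removed by
means of an identity of Kirkup \cite{K}.

\begin{lemma}\label{units}
Let $A$ be a matrix with at least $2d-1$ columns over a commutative ring in
which $d!$ is a unit. Suppose that one row of $A$ consists of units, and let
$A'$ be $A$ with this row deleted. Then $P_d(A)=P_{d-1}(A')$.
\end{lemma}

\begin{proof}
Laplace expansion gives $P_d(A)\subset P_{d-1}(A')$. After scaling the columns
we may assume that the given row consists of ones. Fix $d-1$ rows of $A'$ and a
set $C$ of $2d-1$ columns. For a $(d-1)$-subset $S$ of $C$, let $f_S$ be the
permanent on these rows and the columns $S$. For a $d$-subset $T$ of $C$, the
sum $g_T=\sum_{S\subset T}f_S$ is a generator of $P_d(A)$. It suffices to prove
that
\[
\sum_T(-1)^{|S\cap T|}\,|S\cap T|!\,(d-1-|S\cap T|)!\;g_T=(-1)^{d-1}d!\,f_S .
\]
A $(d-1)$-subset $S'$ with $|S\cap S'|=j$ lies in $j+1$ sets $T$ with
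$|S\cap T|=j$, and in $d-1-j$ sets $T$ with $|S\cap T|=j+1$. For $j<d-1$ these
contributions to the coefficient of $f_{S'}$ cancel. For $j=d-1$ they give the
right-hand side.
\end{proof}

Let $I$ and $J$ be sets of rows and columns with $|I|+|J|\le r-1$, and let $P$
be a prime containing no entry of these lines. Applying the lemma or its
transpose once for each line, we get
\begin{equation}\label{local}
P_r(M)R_P=P_{r-|I|-|J|}(M[I^c,J^c])R_P .
\end{equation}
For $r=2$ there is exactly one embedded prime \cite[Theorem 5.7]{LS}. For larger
$r$ their number grows with the size of $M$.

\begin{corollary}\label{embedded}
If $|I|+|J|=r-2$, then the entries of $M[I^c,J^c]$ generate an embedded prime of
$P_r(M)$. Thus $P_r(M)$ has at least $\binom{m+n}{r-2}$ embedded primes.
\end{corollary}

\begin{proof}
The matrix $M[I^c,J^c]$ has at least three rows and three columns. By
\cite[Theorem 5.7]{LS}, its entries generate an embedded prime $P$ of
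$P_2(M[I^c,J^c])$. Now use \eqref{local}.
\end{proof}

We can now give the description of all the isolated components.

\begin{theorem}\label{primary}
Let $m,n\ge2r-1$. The isolated primary components of $P_r(M)$ are exactly the
ideals
\[
L_\tau+Q,
\]
where $\tau=(I,J,B)$ is a frame of order $s\le r-1$, and $Q$ is the primary
component of $P_{s+1}(B)$ at a core prime of the $(2s\times2s)$-matrix $B$.
\end{theorem}

\begin{proof}
By Theorem~\ref{minimal}, the minimal primes are the ideals $P=L_\tau+\fq$. Fix
one, and let $Q$ be the $\fq$-primary component of $P_{s+1}(B)$. By
\eqref{local}, $P_r(M)R_P=P_{s+1}(M_\tau)R_P$. We claim that this ideal contains
$L_\tau$.

Take a row of $M_\tau$ which does not meet $B$, and write its entries as a
column vector $x$. The subpermanents of size $s+1$ of $M_\tau$ which use this
row are the entries of a product $Nx$, where the matrix $N$ involves only the
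other rows of $M_\tau$. Let $k$ be the fraction field of $R/P$, and suppose that
$Nv=0$ for a nonzero vector $v$ over $k$. Define a homomorphism $R\to k[t]$ by
sending $x$ to $tv$ and every other variable to its class modulo $P$. Its kernel
is a prime which contains $P_{s+1}(M_\tau)$, and hence $P_r(M)$. All entries of
$x$ lie in $P$, so setting $t=0$ shows that the kernel is contained in $P$. It
is smaller than $P$, because some entry of $x$ has a nonzero image. This
contradicts the minimality of $P$.

So the columns of $N$ are independent modulo $P$, and $N$ has a left inverse
over $R_P$. Hence all entries of $x$ lie in $P_{s+1}(M_\tau)R_P$. The same
argument applies to a column of $M_\tau$ which does not meet $B$. Every
generator of $L_\tau$ lies in such a row or column, so the claim follows.

Together with \eqref{contain}, the claim gives
\[
P_r(M)R_P=(L_\tau+P_{s+1}(B))R_P=(L_\tau+Q)R_P .
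\]
The ring $R/(L_\tau+Q)$ is a polynomial ring over $F[B]/Q$, so $L_\tau+Q$ is
$P$-primary. It is therefore the $P$-primary component of $P_r(M)$.
\end{proof}

\end{document}
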